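# Knudsen layer expansions of every order in curved domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sone's slip-flow theory describes a slightly rarefied gas through Stokes equations with slip conditions, corrected by Knudsen layers that solve flat half-space problems. For collision kernels with angular cutoff, the curvature of the wall makes the higher layers singular. We prove that the expansion exists and is valid to every order for the steady linearized Landau equation, and for the steady linearized Boltzmann equation with an angular singularity of order $s\ge 1/2$. The result holds in any smooth bounded domain with Maxwell reflection, without convexity and without a geometric correction. The slip conditions of all orders are local, and their coefficients are universal polynomials in the local geometry of the wall.

## 1. Introduction

This paper concerns the behaviour, as the Knudsen number $\varepsilon$ tends to zero, of the solution $f^\varepsilon$ of the steady linearized problem
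$$
\begin{cases}
\varepsilon\, v\cdot\nabla_x f+Lf=0 & \text{in }\Omega\times\mathbb R^3,\\
\mathcal B\big(f-m(0,U,\Theta)\big)=0 & \text{for incoming velocities on }\partial\Omega,\\
\int_\Omega\langle f,M\rangle\,dx=0 .
\end{cases}\tag{1.1}
$$
Here $M=(2\pi)^{-3/4}e^{-|v|^2/4}$, the distribution of the gas is $M^2+Mf$, $L$ is a linearized collision operator, and $\langle\cdot,\cdot\rangle$ is the pairing of $L^2(\mathbb R^3_v)$. The fluid states
$$
m(p,u,\theta)=\Big(p+u\cdot v+\tfrac{\theta}{2}(|v|^2-5)\Big)M
$$
form a five-dimensional space $\mathcal N$, with orthogonal projection $P$.

The operator $\mathcal B$ expresses Maxwell's reflection law. Let $\nu$ be the inner unit normal at $\sigma\in\partial\Omega$ and let $\mathsf rv=v-2(v\cdot\nu)\nu$. For $v\cdot\nu>0$,
$$
\mathcal Bf=f-(1-\alpha)f\circ\mathsf r-\alpha z_fM,\qquad z_f(\sigma)=\sqrt{2\pi}\int_{v\cdot\nu<0}fM\,|v\cdot\nu|\,dv .
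$$

The model case is the Landau operator with Coulomb interaction, $Lf=-M^{-1}\big(Q(M^2,Mf)+Q(Mf,M^2)\big)$, where
$$
Q(G,F)=\nabla_v\cdot\int a(v-v_*)\big(G(v_*)\nabla F(v)-F(v)\nabla G(v_*)\big)dv_*,\qquad a(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big).
$$
To state the general hypotheses, let $\langle v\rangle=(1+|v|^2)^{1/2}$. We write $H^r_k$ for the space with norm $|f|_{r,k}=\|\langle v\rangle^kf\|_{H^r(\mathbb R^3)}$, and $\mathcal H^r=\bigcap_kH^r_k$.

**Assumption 1.1.** The domain $\Omega\subset\mathbb R^3$ is bounded, connected and smooth, and $\alpha\in(0,1]$ is constant. The wall velocity $U$ and the wall temperature $\Theta$ are smooth on $\partial\Omega$, with $U\cdot\nu=0$.

**Assumption 1.2.** For some $s\in[1/2,1]$, the operator $L:H^s_2\to H^{-s}_{-2}$ is bounded and symmetric, commutes with $O(3)$, and vanishes on $\mathcal N$. Moreover, for $f\in\mathcal H^s$ and $k\ge0$,
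$$
D(f):=\langle Lf,f\rangle\ge c\,|f-Pf|_{s,-2}^2,\tag{1.2}
$$
$$
\langle Lf,\langle v\rangle^{2k}f\rangle\ge c_k|f|^2_{s,k-2}-C_k|f|^2_{0,-2},\tag{1.3}
$$
with positive constants $c,c_k,C_k$.

Both assumptions are in force throughout. No spectral gap is required.

### 1.1. Flat layers and the order of the curvature terms

Near the wall write $x=\sigma+d\,\nu(\sigma)$. Our main result, Theorem 3.6, says that for every $N$
$$
f^\varepsilon(x,v)=\sum_{n=0}^N\varepsilon^n\Big(f_n(x,v)+K_n\big(\sigma;\tfrac d\varepsilon,v\big)\Big)+O(\varepsilon^{N+1}),\tag{1.4}
$$
where:

- the $f_n$ are built from solutions of the Stokes and Laplace equations with slip and jump conditions;
- the $K_n$ do not depend on $\varepsilon$, solve flat half-space problems, and decay faster than any power of $y=d/\varepsilon$;
- the error is measured in $L^2(\Omega;H^s_k)$ for every $k$, and in the natural trace norm on the wall.

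This is the expansion derived formally by Sone [25, Chapter 3]. Its justification meets the following obstacle. In a frame attached to a curved wall, the transport operator contains a centrifugal term, which differentiates in $v$. The equation for $K_{n+1}$ therefore has $\nabla_vK_n$ in its source. With angular cutoff, $K_n$ is in general discontinuous at grazing velocities on the wall, and the half-space problem does not restore the lost derivative. Each layer is then more singular than the previous one.

Without cutoff the layers are still not smooth at the grazing set, and we do not try to improve their regularity. We compare orders instead. The local model $v_3\partial_y+(-\Delta_v)^s$ of the half-space operator has degree $2s$ under the dilations $(y,v)\mapsto(\lambda^{1+2s}y,\lambda v)$, while a velocity derivative has degree one. Accordingly, one step of the recursion reads
$$
L^2_yH^s_v\ \xrightarrow{\ \text{curvature}\ }\ L^2_yH_v^{s-1}\subset L^2_yH^{-s}_v\ \xrightarrow{\ \text{half-space problem}\ }\ L^2_yH^s_v .\tag{1.5}
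$$
The inclusion holds exactly when $s\ge1/2$. In that range the recursion closes in the energy space. It remains to solve the half-space problem and the remainder problem for sources in $H^{-s}_v$.

### 1.2. Applications to long-range interactions and comparison with earlier work

Consider the Boltzmann operator with kernel $|v-v_*|^\gamma b(\cos\vartheta)$, where $-3<\gamma\le1$ and $b(\cos\vartheta)\approx\vartheta^{-2-2s}$. It satisfies
$$
c|f-Pf|^2_{s,\gamma/2}\le D(f)\le C|f|^2_{s,s+\gamma/2},\qquad
\langle Lf,\langle v\rangle^{2k}f\rangle\ge c_k|f|^2_{s,k+\gamma/2}-C_k\|f\|^2_{L^2(|v|<C_k)} .
$$
The first estimate is [1, Propositions 2.1 and 2.2]. The second is contained in [13, Lemma 2.6], where a stronger anisotropic norm is used. The Landau–Coulomb operator satisfies the same estimates with $s=1$ and $\gamma=-3$, by [14] and [26, Lemma 9]. Assumption 1.2 thus covers the Landau operator and the above Boltzmann kernels with $1/2\le s<1$. These include the repulsive potentials $r^{-a}$ with $1<a\le2$.

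The existing asymptotic theory deals mostly with cutoff kernels. Half-space problems were solved in [2, 6, 12, 18], and the steady hydrodynamic limit in general domains was proved in [10, 22]. Expansions of arbitrary order with Knudsen layers are known for a flat wall [15].

For a curved wall, Sone found an additional sublayer at the bottom of the Knudsen layer [24]. The singular curvature terms of second order are studied in [16]. Wu and Guo [28] showed for neutron transport that the grazing singularity obstructs the classical construction. They introduced $\varepsilon$-dependent layers with a geometric correction, which were later used for the Boltzmann equation in disks and convex domains [17, 27, 29].

For long-range interactions in bounded domains, global solutions near equilibrium are constructed in [5, 8, 23], and hypocoercivity estimates that are uniform in $\varepsilon$ are proved in [3]. An early diffusion approximation for a model Fokker–Planck equation is [7].

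We know of no earlier proof of (1.4) to all orders, with $\varepsilon$-independent layers, in a general curved domain for any Boltzmann or Landau operator. Our results concern the linearized steady problem. We make no claim about the nonlinear equation or about the expansion for $s<1/2$.

## 2. Kinetic energy spaces and Green's formula

In this section $\mathcal O$ is either $\Omega$ or a bounded interval of the variable $y=x_3$. We write $T=v\cdot\nabla_x$. On an interval this means $T=v_3\partial_y$, and $\nu=\pm e_3$.

Let $\|\cdot\|_{r,k}$ be the norm of $L^2(\mathcal O;H^r_k)$, and set
$$
W(\mathcal O)=\{f:\ \|f\|_{s,2}+\|Tf\|_{-s,-2}<\infty\}.
$$
We equip $\Sigma=\partial\mathcal O\times\mathbb R^3$ with the measure $d\mu=|v\cdot\nu|\,dv\,d\sigma$. Its incoming part is $\Sigma_-=\{v\cdot\nu>0\}$ and its outgoing part is $\Sigma_+=\{v\cdot\nu<0\}$. The $L^2(d\mu)$ norms of $\langle v\rangle^kf$ on $\Sigma$ and on $\Sigma_\pm$ are denoted by $[f]_k$ and $[f]_{\pm,k}$.

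Traces in $L^2(d\mu)$ are a delicate matter (see [21]). We only need the energy identity for functions already known to have such a trace. It follows by renormalization, as in [20, 30].

**Lemma 2.1.** *Every $f\in W(\mathcal O)$ has a trace in $L^1_{\rm loc}(d\mu)$, characterized by*
$$
\int_{\mathcal O}\big(\langle Tf,\psi\rangle+\langle f,T\psi\rangle\big)dx=\int_{\Sigma_+}f\psi\,d\mu-\int_{\Sigma_-}f\psi\,d\mu,\qquad\psi\in C_c^\infty(\overline{\mathcal O}\times\mathbb R^3).\tag{2.1}
$$
*It satisfies*
$$
\int_{\Sigma\cap\{|v|<1\}}f^2(v\cdot\nu)^2\,dv\,d\sigma\le C\big(\|f\|^2_{s,-2}+\|Tf\|^2_{-s,-2}\big).\tag{2.2}
$$
*If $[f]_0<\infty$, then (2.1) also holds when $\psi/M$ is a polynomial in $v$ with coefficients in $H^1(\mathcal O)$. If $k\ge0$ and $\|f\|_{s,2k+2}+[f]_k<\infty$, then*
$$
2\int_{\mathcal O}\langle Tf,\langle v\rangle^{2k}f\rangle\,dx=[f]^2_{+,k}-[f]^2_{-,k}.\tag{2.3}
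$$

*Proof.* Let $F=\chi(v)f$ with $\chi\in C_c^\infty$. Localize $F$ by a partition of unity in $x$, translate each boundary piece across the boundary, and mollify in $x$. The last two operations commute with $T$. A final mollification in $v$ gives smooth functions $F_j$, with velocity support in a fixed ball, such that $F_j\to F$ in $L^2H^s$ and $TF_j\to TF$ in $L^2H^{-s}$.

For smooth $G$ of compact velocity support, smooth $a(x,v)$, and $\beta\in C^1$ with $\beta(0)=0$,
$$
\iint\big(a\,\beta'(G)\,TG+\beta(G)\,Ta\big)\,dv\,dx=-\int_\Sigma a\,\beta(G)\,v\cdot\nu\,dv\,d\sigma .\tag{2.4}
$$
Take $\beta(t)=t^2/2$ and $a=v\cdot\nu(x)$, with $\nu$ smoothly extended to $\overline{\mathcal O}$. This shows that the traces of $F_j$ converge in $L^2((v\cdot\nu)^2dv\,d\sigma)$, hence in $L^1(d\mu)$. It also gives (2.1) and (2.2). The larger class of test functions follows by approximation.

Now assume $[f]_k<\infty$. In (2.4) take $a=1$, $G=F_j$ and $\beta=\beta_R$, where $\beta_R'(t)=\max(-R,\min(t,R))$. The boundary term converges because $\beta_R$ is Lipschitz. The functions $\beta_R'(F_j)$ are bounded in $L^2H^s$, since $s\le1$, and they converge in $L^2$. They therefore converge weakly in $L^2H^s$, and (2.4) holds for $F$.

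Let $R\to\infty$, using the same weak convergence in the interior and dominated convergence on $\Sigma$. We obtain $2\int\langle TF,F\rangle=[F]_{+,0}^2-[F]_{-,0}^2$. To get (2.3), take $\chi=\langle v\rangle^k\chi_0(v/R)$ with a standard cutoff $\chi_0$, and let $R\to\infty$ again. $\square$

In one dimension we use a local version. Suppose $f\in W(0,\ell)\cap L^2H^s_{2k+2}$ has a trace at $y=0$ with finite norm $[f]_k$. Mollification in $y$ shows that $\langle v_3f,\langle v\rangle^{2k}f\rangle$ is absolutely continuous, with derivative $2\langle Tf,\langle v\rangle^{2k}f\rangle$. Applying (2.3) to a cutoff of $f$ shows that its value at $0$ is the contribution of that endpoint to $[f]^2_{-,k}-[f]^2_{+,k}$.

We next record the properties of the wall. Put $f^\circ=f-z_fM$ on $\Sigma$, and $Jg=\int_{v\cdot\nu>0}gM\,v\cdot\nu\,dv$. Then $\mathcal BM=0$ and
$$
J\mathcal Bf=\langle f,(v\cdot\nu)M\rangle .\tag{2.5}
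$$
At each $\sigma$, the outgoing part of $f^\circ$ is orthogonal to $M$ in $L^2(|v\cdot\nu|dv)$. The incoming part equals $(1-\alpha)f^\circ\circ\mathsf r+\mathcal Bf$. Since $\alpha>0$, expanding the squares gives
$$
[f]^2_{+,0}-[f]^2_{-,0}\ge c[f^\circ]_0^2-C[\mathcal Bf]^2_{-,0}-2\int_{\partial\mathcal O}z_f\,J\mathcal Bf\,d\sigma .\tag{2.6}
$$
The triangle inequality gives
$$
[f]^2_{+,k}-[f]^2_{-,k}\ge c[f]_k^2-C_k\big([\mathcal Bf]^2_{-,k}+\|z_f\|^2_{L^2(\partial\mathcal O)}\big).\tag{2.7}
$$

Finally we turn to $L$. The Cauchy–Schwarz inequality for $D$ yields
$$
|Lf|^2_{-s,-2}\le C\,D(f).\tag{2.8}
$$
Given $\lambda>0$ and $k\ge0$, it follows from (1.2) and (1.3) that, for $A$ large,
$$
\langle(L+\lambda P)\phi,\omega\phi\rangle\ge c|\phi|^2_{s,k-2},\qquad\omega=A+\langle v\rangle^{2k}.\tag{2.9}
$$

We use Lions' lemma [19] in the following form. Let $\Phi$ be a pre-Hilbert space continuously embedded in a Hilbert space $F$. Let $\mathfrak a$ be a bilinear form on $F\times\Phi$, continuous in its first argument, with $\mathfrak a(\phi,\phi)\ge c\|\phi\|_\Phi^2$. Then every continuous linear form on $\Phi$ equals $\mathfrak a(f,\cdot)$ for some $f\in F$.

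**Lemma 2.2.** *If $S\in\mathcal H^{-s}$ and $PS=0$, there is a unique $f=L^{-1}S\in\mathcal H^s$ with $Lf=S$ and $Pf=0$.*

*Proof.* By (2.9) and Lions' lemma with $\Phi=C_c^\infty$, the equation $(L+P)f=S$ has a solution in $H^s_{k-2}$ for each $k\ge4$. By (1.2) it has at most one solution in $H^s_2$, so $f\in\mathcal H^s$. Applying $P$ gives $Pf=0$. $\square$

## 3. Construction of the expansion and error bounds

The construction rests on two solvability results, proved in Appendices A and B.

**Proposition 3.1.** *Let $\mathcal O$ be as in Section 2 and $0<\varepsilon\le1$. Suppose that $\|S\|_{-s,k}+[g]_{-,k}<\infty$ for all $k$, and that*
$$
\int_{\mathcal O}\langle S,M\rangle\,dx+\varepsilon\int_{\partial\mathcal O}Jg\,d\sigma=0.\tag{3.1}
$$
*Then there is exactly one $f\in W(\mathcal O)$ with $[f]_0<\infty$ such that $\varepsilon Tf+Lf=S$, $\mathcal Bf=g$ and $\int_{\mathcal O}\langle f,M\rangle dx=0$. For $k\ge4$,*
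$$
\|f\|_{s,k-2}+[f]_k\le C\varepsilon^{-4}\big(\|S\|_{-s,k+2}+[g]_{-,k}\big),\tag{3.2}
$$
*where $C$ depends only on $\mathcal O,L,\alpha,k$.*

Condition (3.1) is necessary, by (2.5) and (2.1) with $\psi=M$. It holds for (1.1) because $J\mathcal Bm(0,U,\Theta)=U\cdot\nu=0$. Thus $f^\varepsilon$ is well defined.

On the half-line we use three spaces:

- $\mathcal X^r$ consists of the $K$ with $(1+y)^jK\in L^2(\mathbb R_+;H^r_k)$ for all $j,k$;
- $\mathcal Y$ consists of the $K\in\mathcal X^s$ with $v_3\partial_yK\in L^2(\mathbb R_+;H^{-s}_{-2})$ and $[K]_k<\infty$ for all $k$;
- $\mathcal G$ consists of the $g$ on $\{v_3>0\}$ with $[g]_{-,k}<\infty$ for all $k$.

**Proposition 3.2.** *For every $(S,g)\in\mathcal X^{-s}\times\mathcal G$ there is a unique $(K,u,\theta)\in\mathcal Y\times\mathbb R^3\times\mathbb R$ such that*
$$
v_3\partial_yK+LK=S\quad(y>0),\qquad\mathcal B\big(K+m(0,u,\theta)\big)=g\quad(y=0).
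$$
*Moreover,*
$$
u_3=Jg+\int_0^\infty\langle S,M\rangle\,dy.\tag{3.3}
$$

We first build the interior terms. Let $\eta=\langle L^{-1}(v_1v_2M),v_1v_2M\rangle>0$ be the viscosity. A *Stokes triple* is a triple $Z=(u,\theta,p)$, smooth on $\overline\Omega$, with
$$
\eta\Delta u=\nabla p,\qquad\operatorname{div}u=0,\qquad\Delta\theta=0,\qquad\int_\Omega p\,dx=0 .
$$
With $\mathsf A=-L^{-1}(I-P)T$, set
$$
H_j[Z]=\mathsf A^j\,m(0,u,\theta)+\delta_{j1}\,pM,\qquad j\ge0 .
$$
The first term is a finite sum $\sum_lb_l(x)h_l(v)$. The $b_l$ are the components of $\nabla^ju$ and $\nabla^j\theta$, and the $h_l\in\mathcal H^s$ are fixed functions. By isotropy, the same formula holds in every orthonormal frame. The next lemma is the classical Grad–Hilbert construction (cf. [25]).

**Lemma 3.3.** *We have $LH_0=0$ and $LH_{j+1}+TH_j=0$ for $j\ge0$. Moreover, $\langle H_j,vM\rangle=0$ for $j\ge1$.*

*Proof.* The first and last claims are immediate. For the second,
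$$
LH_{j+1}+TH_j=PT\mathsf A^jm(0,u,\theta)+\delta_{j1}(v\cdot\nabla p)M .
$$
For $j=0$ the right side is $\frac13|v|^2M\operatorname{div}u=0$.

In general, $PT\mathsf A^jm(0,\cdot,\cdot)$ is an $O(3)$-equivariant operator with constant coefficients, homogeneous of order $j+1$. The blocks of its symbol are therefore combinations of $|\xi|^{2l}$, $|\xi|^{2l}\xi$, $|\xi|^{2l}I$ and $|\xi|^{2l}\xi\otimes\xi$.

For $j\ge2$ the operator thus involves only $\Delta\theta$, $\operatorname{div}u$, $\Delta^2u$ and their derivatives, all of which vanish. For $j=1$ only a multiple of $(v\cdot\Delta u)M$ remains. Evaluating the operator on $u=(\phi(x_2),0,0)$ shows that the coefficient is $-\eta$, so this term cancels the pressure term. $\square$

We now turn to the layers. A *frame* is a smooth map $O$ from an open set $V\subset\partial\Omega$ to $O(3)$ with $O(\sigma)e_3=\nu(\sigma)$.

**Definition 3.4.** Let $E$ be one of the spaces $\mathcal X^r,\mathcal Y,\mathcal G$. An *$E$-profile* is a family $K(\sigma;y,v)$, $\sigma\in\partial\Omega$, that in every frame is a finite sum
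$$
K(\sigma;y,O(\sigma)w)=\sum_la_l(\sigma)\,k_l(y,w),\qquad a_l\in C^\infty(V),\quad k_l\in E.\tag{3.4}
$$
For $E=\mathcal G$ the variable $y$ is absent.

For example, $\mathcal BH_j[Z]$ is a $\mathcal G$-profile. Given an $\mathcal X^{-s}$-profile $S$ and a $\mathcal G$-profile $g$, we can apply Proposition 3.2 at each $\sigma$, with $\nu(\sigma)$ in place of $e_3$. By uniqueness and isotropy, the result does not depend on the frame. By linearity, $K$ is a $\mathcal Y$-profile and $(u,\theta)$ is smooth on $\partial\Omega$.

Let $\kappa=-\nabla_\sigma\nu$ be the shape operator and $v_\tau$ the tangential part of $v$. Define
$$
T_iK=y^i\,(\kappa^iv_\tau)\cdot\nabla_\sigma K,\qquad i\ge0,
$$
where $\nabla_\sigma$ is taken at fixed $y$ and fixed Cartesian velocity $v$.

Choose $d_0>0$ such that $(\sigma,d)$ are coordinates for $d<2d_0$. Fix a smooth function $\zeta$ with $\zeta=1$ on $[0,d_0/2]$ and $\zeta=0$ on $[d_0,\infty)$, and set
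$$
K^\varepsilon(x,v)=\zeta(d)\,K(\sigma;d/\varepsilon,v).
$$
A *layer remainder* is an $\varepsilon$-dependent function $r$, supported in $\{d\le d_0\}$, such that $|r(x)|_{-s,k}\le\varrho_k(d/\varepsilon)$ for every $k$. Here $\varrho_k\in L^1\cap L^2(\mathbb R_+)$ must be independent of $\varepsilon$.

The following lemma makes (1.5) precise. It is the only place where $s\ge1/2$ is used.

**Lemma 3.5.** *Let $K$ be a $\mathcal Y$-profile. Then every $T_iK$ is an $\mathcal X^{-s}$-profile. The function $K^\varepsilon$ belongs to $W(\Omega)$ and has trace $K(\sigma;0,v)$. For each $q\ge0$ there is a layer remainder $r$ such that*
$$
\varepsilon TK^\varepsilon=\Big((v\cdot\nu)\partial_yK+\sum_{i<q}\varepsilon^{i+1}T_iK\Big)^{\varepsilon}+\varepsilon^{q+1}r.\tag{3.5}
$$

*Proof.* Let $\xi$ be a smooth tangent field and $w=O^{\mathsf T}v$. By (3.4),
$$
\partial_\xi K=\sum_l\Big((\partial_\xi a_l)\,k_l+a_l\,\big((\partial_\xi O)^{\mathsf T}Ow\big)\cdot\nabla_wk_l\Big).\tag{3.6}
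$$
Also $\kappa^iv_\tau=w_1\kappa^iOe_1+w_2\kappa^iOe_2$. Hence $T_iK$ is a finite combination, with smooth coefficients, of the functions $y^iw_ak_l$ and $y^iw_aw_b\partial_{w_c}k_l$. These belong to $\mathcal X^{s-1}\subset\mathcal X^{-s}$.

Since $Td=v\cdot\nu$ and $T\sigma=(I-d\kappa)^{-1}v_\tau$, the chain rule gives, for smooth $k_l$,
$$
\varepsilon TK^\varepsilon=\zeta\,(v\cdot\nu)\partial_yK+\varepsilon\zeta\,\big((I-d\kappa)^{-1}v_\tau\big)\cdot\nabla_\sigma K+\varepsilon\zeta'\,(v\cdot\nu)K .\tag{3.7}
$$
For fixed $\varepsilon$ and bounded velocities, (3.6) bounds the right side in $L^2H^{-s}$ by the norms of $k_l$ in $L^2H^s$ and of $w_3\partial_yk_l$ in $L^2H^{-s}$. Apply the approximation from the proof of Lemma 2.1 to radial velocity cutoffs of the $k_l$. It extends (3.7) and the identification of the trace to all $k_l\in\mathcal Y$. In particular $K^\varepsilon\in W(\Omega)$.

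Finally, insert into (3.7) the identities
$$
(I-d\kappa)^{-1}=\sum_{i<q}(\varepsilon y\kappa)^i+(\varepsilon y\kappa)^q(I-d\kappa)^{-1},\qquad\zeta'=(\varepsilon y)^qd^{-q}\zeta' .
$$
This gives (3.5) with $\varrho_k(y)=C(1+y)^q\sum_l|k_l(y)|_{s,k+2}$, where the sum runs over a finite cover of $\partial\Omega$ by frames. $\square$

For a Stokes triple $Z$, put $\mathsf K_0[Z]=0$. By Lemma 3.5 and Proposition 3.2, the recursion
$$
\begin{cases}
(v\cdot\nu)\partial_y\mathsf K_j+L\mathsf K_j=-\displaystyle\sum_{i=0}^{j-1}T_i\mathsf K_{j-1-i},&y>0,\\[2mm]
\mathcal B\big(\mathsf K_j+H_j[Z]+m(0,\mathcal S_j)\big)=0,&y=0,
\end{cases}\tag{3.8}
$$
defines, for every $j\ge1$, a $\mathcal Y$-profile $\mathsf K_j[Z]$ and a smooth function $\mathcal S_j[Z]:\partial\Omega\to\mathbb R^3\times\mathbb R$. We call $\mathcal S_j$ the *slip operator of order $j$*.

We look for Stokes triples $Z_n=(u_n,\theta_n,p_n)$ with the boundary values
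$$
(u_0,\theta_0)=(U,\Theta),\qquad(u_n,\theta_n)=\sum_{j=1}^n\mathcal S_j[Z_{n-j}]\quad(n\ge1).\tag{3.9}
$$
For constants $c_n$, we then set
$$
f_n=c_nM+\sum_{j=0}^nH_j[Z_{n-j}],\qquad K_n=\sum_{j=1}^n\mathsf K_j[Z_{n-j}],\qquad f^{(N)}=\sum_{n=0}^N\varepsilon^n(f_n+K_n^\varepsilon).\tag{3.10}
$$
Note that $Pf_n=m(c_n+p_{n-1},u_n,\theta_n)$, with $p_{-1}=0$.

**Theorem 3.6.** *The conditions (3.9) determine a unique sequence of Stokes triples. There are constants $c_n$ such that, for all $N,k\ge0$ and $0<\varepsilon\le1$, the solution of (1.1) satisfies*
$$
\|f^\varepsilon-f^{(N)}\|_{s,k}+[f^\varepsilon-f^{(N)}]_k\le C\varepsilon^{N+1}.\tag{3.11}
$$
*The constant $C$ depends only on $\Omega,L,\alpha,U,\Theta,\zeta,N,k$.*

The second theorem describes the slip laws, and shows that the expansion holds pointwise away from the wall.

**Theorem 3.7.** *(i) Fix $\sigma\in\partial\Omega$. Choose Cartesian coordinates centred at $\sigma$ with $\nu(\sigma)=e_3$, and write the wall locally as $x_3=\varphi(x_1,x_2)$. Then $\mathcal S_j[Z](\sigma)$ is a linear combination of the derivatives of $(u,\theta)$ at $\sigma$ of orders $1,\dots,j$. The coefficients are polynomials in the derivatives of $\varphi$ at $0$ of orders $2,\dots,j$. These polynomials depend only on $L$, $\alpha$ and $j$.*

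*(ii) For every open $\Omega'\Subset\Omega$ and all integers $N,k,l\ge0$,*
$$
\Big\|f^\varepsilon-\sum_{n=0}^N\varepsilon^nf_n\Big\|_{C^l(\overline{\Omega'};H^s_k)}\le C\varepsilon^{N+1}.
$$

**Remark 3.8.** The function $\mathcal S_1[Z]$ depends linearly on $\nabla\theta$ and on the traceless tensor $e=\nabla u+\nabla u^{\mathsf T}$. It is equivariant under the orthogonal maps that fix $\nu$, and its normal velocity vanishes by (3.3). Hence
$$
\mathcal S_1[Z]=\big(\beta_1(e\nu)_\tau+\beta_2\nabla_\tau\theta,\ \ \beta_3\,\partial_\nu\theta+\beta_4\,\nu\cdot e\nu\big),
$$
with constants $\beta_i$ that depend only on $L$ and $\alpha$. These are the laws of viscous slip, thermal creep and temperature jump. Curvature first enters the coefficients in $\mathcal S_2$.

**Remark 3.9.** The boundary term in (3.11) controls the stress and the energy flux at the wall in $L^2(\partial\Omega)$. So the force, torque and heat transfer on each component of $\partial\Omega$ have complete asymptotic expansions in integer powers of $\varepsilon$.

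### 3.1. Proof of Theorem 3.6

*Step 1: the residual.* Suppose that $Z_0,\dots,Z_N$ satisfy (3.9), and let the $c_n$ be arbitrary. By Lemma 3.3, $Lf_0=0$ and $Lf_{n+1}+Tf_n=0$ for $n<N$. Summing (3.8) gives, for $n\le N+1$,
$$
(v\cdot\nu)\partial_yK_n+LK_n=S_n,\qquad S_n:=-\sum_{i=0}^{n-1}T_iK_{n-1-i}.
$$
By (3.8) and (3.9), $\mathcal B(f_n+K_n)=0$ for $1\le n\le N$. Thus the boundary condition holds exactly:
$$
\mathcal Bf^{(N)}=\mathcal Bm(0,U,\Theta).\tag{3.12}
$$
Apply (3.5) to $K_n$ with $q=N+1-n$, multiply by $\varepsilon^n$ and sum. The terms of order at most $N$ cancel, and
$$
(\varepsilon T+L)f^{(N)}=\varepsilon^{N+1}\big(Tf_N-S_{N+1}^\varepsilon\big)+\varepsilon^{N+2}r\tag{3.13}
$$
with a layer remainder $r$.

*Step 2: solvability of the Stokes problems.* Smooth boundary values of $(u,\theta)$ determine a unique Stokes triple, provided that $\int_{\partial\Omega}u\cdot\nu\,d\sigma=0$ [11, Chapter IV]. This condition holds for $Z_0$.

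Assume that $Z_0,\dots,Z_N$ have been found. By (2.5) and Lemma 3.3, $J\mathcal BH_j=0$ for $j\ge1$. By (3.3), the total flux of the data prescribed for $Z_{N+1}$ is therefore
$$
\mathcal F=\int_{\partial\Omega}\int_0^\infty\langle S_{N+1},M\rangle\,dy\,d\sigma .
$$
Pair (3.13) with $M$ and integrate over $\Omega$. The left side vanishes by (2.1), (2.5) and (3.12). On the right, $\langle Tf_N,M\rangle=\operatorname{div}u_N=0$. Near the wall,
$$
dx=\varepsilon\det(I-\varepsilon y\kappa)\,dy\,d\sigma .\tag{3.14}
$$
We obtain $0=-\varepsilon^{N+2}\mathcal F+O(\varepsilon^{N+3})$. Since $\mathcal F$ does not depend on $\varepsilon$, it is zero, and $Z_{N+1}$ exists.

*Step 3: the mass.* The determinant in (3.14) is a polynomial in $\varepsilon y$. The cutoff $\zeta$ changes the mass of a layer by $O(\varepsilon^q)$ for every $q$. Hence
$$
\int_\Omega\langle f^{(N)},M\rangle\,dx=\sum_{n=0}^N\varepsilon^n\big(c_n|\Omega|+\mathsf b_n\big)+O(\varepsilon^{N+1}),
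$$
where the $\mathsf b_n$ depend neither on $N$ nor on the constants $c_i$. We choose $c_n=-\mathsf b_n/|\Omega|$.

*Step 4: the remainder.* Choose $c^\varepsilon=O(\varepsilon^{N+5})$ so that $R=f^\varepsilon-f^{(N+4)}+c^\varepsilon M$ has zero mass. By Lemma 3.5, $R\in W(\Omega)$ and $[R]_0<\infty$. By (3.12) and (3.13), $\mathcal BR=0$ and $\|(\varepsilon T+L)R\|_{-s,k}=O(\varepsilon^{N+5})$ for every $k$.

Proposition 3.1 gives $\|R\|_{s,k}+[R]_k=O(\varepsilon^{N+1})$. The difference $f^{(N+4)}-f^{(N)}$ obeys the same bound, and (3.11) follows. $\square$

### 3.2. Proof of Theorem 3.7

(i) Use $(x_1,x_2)$ as coordinates on the wall. Take the frame obtained by orthonormalizing the coordinate vectors, which is a fixed smooth function of $\nabla\varphi$.

We claim that $\mathsf K_j[Z]$ has the form (3.4), with functions $k_l$ that depend only on $L,\alpha,j$. Each coefficient $a_l$ is the product of a derivative of $(u,\theta)$ of order between $1$ and $j$, a fixed smooth function of $\nabla\varphi$, and a monomial in the derivatives of $\varphi$ of orders $2,\dots,j$. The components of $\mathcal S_j[Z]$ are fixed linear combinations of such coefficients.

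The datum $\mathcal BH_j[Z]$ has coefficients of this kind, because $\mathcal BM=0$. By (3.6) and induction, so does the source in (3.8). The claim follows by linearity. Evaluating at the origin, where $\nabla\varphi=0$, proves (i).

(ii) We first prove a whole-space estimate. Let $F\in\bigcap_kL^2(\mathbb R^3;H^s_k)$ solve $\varepsilon TF+LF=G$. Take the Fourier transform in $x$, and fix $|\xi|\ge1$ and $k\ge4$. Put $X=|\hat F|_{s,k-2}$ and $\delta=|\hat G|_{-s,k+2}$.

The real part of the energy identity gives $D(\hat F)\le C\delta X$. By (2.8),
$$
|(v\cdot\xi)\hat F|_{-s,-2}\le C\varepsilon^{-1}\big(D(\hat F)^{1/2}+\delta\big).
$$
Multiplication by $v\cdot\xi/|\xi|$ is injective on $\mathcal N$, uniformly in $\xi$. Together with (1.2), this shows that the same right side bounds $|\hat F|_{0,-2}$. Now (1.3) gives $X^2\le C\varepsilon^{-2}\delta(X+\delta)$. Therefore
$$
|\hat F|_{s,k-2}+|(v\cdot\xi)\hat F|_{-s,-2}\le C\varepsilon^{-2}|\hat G|_{-s,k+2}.\tag{3.15}
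$$

Next we use a standard hypoelliptic inequality (cf. [4]). For $\rho\ge1$,
$$
\|\phi\|_{L^2}\le C\rho^{-s}\|\phi\|_{H^s}+C\rho^{1+s}|\xi|^{-1}\|(v\cdot\xi)\phi\|_{H^{-s}} .
$$
To see it, compare the Fourier transform of $\phi$ on the ball of radius $\rho$ with its translate by $2\rho\,\xi/|\xi|$, using the fundamental theorem of calculus.

Take $\phi=\langle v\rangle^{-2}\hat F$ and $\rho=|\xi|^{1/(1+2s)}$. Combine the result with (3.15) and with $|\hat F|^2_{0,k}\le|\hat F|_{0,-2}|\hat F|_{0,2k+2}$. With $\tau=s/(2+4s)$, we find that for every $r\ge0$ and $k$ there is $k'$ such that
$$
\|F\|_{H^r_xH^s_k}+\|F\|_{H^{r+\tau}_xH^0_k}\le C\varepsilon^{-2}\big(\|G\|_{H^r_xH^{-s}_{k'}}+\|F\|_{L^2_xH^s_{k'}}\big).\tag{3.16}
$$
The last term accounts for the frequencies $|\xi|<1$.

Now let $R=f^\varepsilon-\sum_{n\le N'}\varepsilon^nf_n$. By Theorem 3.6 and the decay of the layers, $R=O(\varepsilon^{N'+1})$ in $L^2_{\rm loc}(\Omega;H^s_k)$ for all $k$. For $\chi\in C_c^\infty(\Omega)$,
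$$
(\varepsilon T+L)(\chi R)=\varepsilon(T\chi)R-\varepsilon^{N'+1}\chi\,Tf_{N'} .
$$
Apply (3.16) repeatedly, with shrinking cutoffs. Each application gains $\tau$ derivatives in $x$ and loses at most a factor $\varepsilon^{-2}$. By Sobolev embedding, $\|R\|_{C^l(\overline{\Omega'};H^s_k)}\le C\varepsilon^{N'+1-n_l}$, where $n_l$ does not depend on $N'$. Choosing $N'\ge N+n_l$ proves (ii). $\square$

## Appendix A. Proof of Proposition 3.1

*Step 1: the a priori estimate.* Let $f$ be a solution of zero mass for which all the norms $\|f\|_{s,k}$ and $[f]_k$ are finite. Fix $k\ge4$ and put
$$
\delta=\|S\|_{-s,k+2}+[g]_{-,k},\qquad X=\|f\|_{s,k-2}+[f]_k,
$$
$$
E^2=\int_{\mathcal O}D(f)\,dx+[f^\circ]_0^2,\qquad Y=\varepsilon^{-1}(E+\delta).
$$
The unweighted identity (2.3) and the inequality (2.6) give
$$
\varepsilon E^2\le C\delta(X+\delta).\tag{A.1}
$$
By the equation, (1.2) and (2.8),
$$
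\|Tf\|_{-s,-2}+\|f-Pf\|_{s,-2}+[f^\circ]_0\le CY .
$$

We estimate $Pf=m(p,u,\theta)$ by the test function method of [9]. Let $\psi/M$ be a polynomial in $v$ of degree at most three, with coefficients in $H^1(\mathcal O)$. Suppose that $\langle\psi,(v\cdot\nu)M\rangle=0$ on $\partial\mathcal O$. Then $f$ may be replaced by $f^\circ$ on the right of (2.1), so that
$$
\Big|\int_{\mathcal O}\langle Pf,T\psi\rangle\,dx\Big|\le CY\|\psi\|_{H^1_xL^2_v}.
$$
We make three choices.

- Take $\psi=\frac12(|v|^2-5)(v\cdot\nabla\phi)M$, where $\phi\in H^2\cap H^1_0$ solves $\Delta\phi=\theta$. Then $\langle Pf,T\psi\rangle=\frac52\theta^2$.
- Take $\psi=\big((v\otimes v-\frac13|v|^2I):\nabla\phi\big)M$, where the vector field $\phi\in H^2\cap H^1_0$ solves $\Delta\phi+\frac13\nabla\operatorname{div}\phi=u$. Then $\langle Pf,T\psi\rangle=|u|^2$.
- Take $\psi=(v\cdot\phi)M$, where $\phi\in H^1_0$ is Bogovskii's solution of $\operatorname{div}\phi=p-\bar p$ [11, Chapter III] and $\bar p$ is the mean of $p$. Then $\langle Pf,T\psi\rangle=p(p-\bar p)$.

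The boundary requirement holds in the first case because $\int v_1^2(|v|^2-5)M^2dv=0$. It holds in the second by parity, and in the third because $\phi$ vanishes on $\partial\mathcal O$. On an interval, all these functions depend on $x_3$ only.

Since the mass is zero, $\bar p=\bar\theta$. We conclude that $\|f\|_{s,-2}\le CY$. Since $z_fM=f-f^\circ$, estimate (2.2) then gives $\|z_f\|_{L^2}\le CY$.

The weighted identity (2.3), together with (1.3) and (2.7), now yields $\varepsilon X^2\le CY^2$. By (A.1), $X^2\le C\varepsilon^{-4}\delta(X+\delta)$, which proves (3.2).

*Step 2: uniqueness.* Let $S=0$ and $g=0$. The unweighted identity gives $E=0$, and the test functions give $Pf=0$. These two arguments require only $f\in W(\mathcal O)$ and $[f]_0<\infty$.

*Step 3: a penalized problem.* For $0<\lambda<\alpha$, consider
$$
\varepsilon Tf+Lf=S-\lambda Pf,\qquad\mathcal Bf=g-\lambda z_fM.\tag{A.2}
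$$
The boundary condition reads $f=\mathcal R_\lambda f+g$ on $\Sigma_-$, where $\mathcal R_\lambda h=(1-\alpha)h^\circ\circ\mathsf r+(1-\lambda)z_hM$. We have
$$
[\mathcal R_\lambda h]_{-,0}\le(1-\lambda)[h]_{+,0},\qquad[\mathcal R_\lambda h]_{-,k}\le(1-\alpha)[h]_{+,k}+C_k[h]_{+,0}.
$$
Fix $k\ge4$. For $A$ large, (2.9) holds and $\mathcal R_\lambda$ has norm $\rho<1$ from $L^2(\Sigma_+,\omega\,d\mu)$ to $L^2(\Sigma_-,\omega\,d\mu)$.

We apply Lions' lemma with $F=L^2(\mathcal O;H^s_{k-2})\times L^2(\Sigma_+,\omega\,d\mu)$. The space $\Phi=C_c^\infty(\overline{\mathcal O}\times\mathbb R^3)$ has squared norm $\|\phi\|^2_{s,k-2}+[\phi]_k^2$ and is embedded by $\phi\mapsto(\phi,\phi|_{\Sigma_+})$. Set
$$
\mathfrak a((f,h),\phi)=\int_{\mathcal O}\big(\langle(L+\lambda P)f,\omega\phi\rangle-\varepsilon\langle f,\omega T\phi\rangle\big)dx+\varepsilon\int_{\Sigma_+}h\,\omega\phi\,d\mu-\varepsilon\int_{\Sigma_-}(\mathcal R_\lambda h)\,\omega\phi\,d\mu .
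$$
Integration by parts gives
$$
\mathfrak a(\phi,\phi)\ge c\|\phi\|^2_{s,k-2}+\tfrac\varepsilon2(1-\rho)[\phi]_k^2 .
$$
Hence some $(f,h)$ represents the linear form $\int\langle S,\omega\phi\rangle dx+\varepsilon\int_{\Sigma_-}g\,\omega\phi\,d\mu$.

This $f$ solves the equation in (A.2), so it belongs to $W(\mathcal O)$. Comparison with (2.1) shows that its trace is $h$ on $\Sigma_+$ and $\mathcal R_\lambda h+g$ on $\Sigma_-$. By (2.3), problem (A.2) has at most one solution in $W(\mathcal O)$ with $[f]_0<\infty$. So the solution $f^\lambda$ does not depend on $k$, and all its weighted norms are finite.

*Step 4: removing the penalty.* Write $f^\lambda=c^\lambda M+\tilde f^\lambda$, where $\tilde f^\lambda$ has zero mass. The mass balance for (A.2), together with (3.1), gives
$$
c^\lambda|\mathcal O|+\frac{\varepsilon}{\sqrt{2\pi}}\int_{\partial\mathcal O}\big(c^\lambda+z_{\tilde f^\lambda}\big)d\sigma=0 .
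$$
Thus $|c^\lambda|\le C[\tilde f^\lambda]_0$. Step 1, applied to $\tilde f^\lambda$, yields $X\le C\varepsilon^{-4}(\delta+\lambda X)$.

For fixed $\varepsilon$, every weighted norm of $\tilde f^\lambda$ and of its trace therefore stays bounded as $\lambda\to0$. The equation, formula (2.1) and the boundary condition pass to the weak limit, which is the required solution. $\square$

## Appendix B. Proof of Proposition 3.2

Approximation by slabs and the use of conserved fluxes go back to [2]; see [12] for soft cutoff potentials. The argument below uses only Assumption 1.2 and allows sources in $H^{-s}$.

*Step 1: the flux formula and uniqueness.* We have $\partial_y\langle v_3K,M\rangle=\langle S,M\rangle$. Integrating and using (2.5) gives (3.3).

Now let $S=0$, $g=0$ and $f=K+m$, with $m=m(0,u,\theta)$. The function $P(v_3K)$ is constant and square integrable, so it vanishes. Also $\langle v_3m,m\rangle=0$. Hence $\langle v_3f,f\rangle=\langle v_3K,K\rangle$ is integrable on $\mathbb R_+$.

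Its derivative is $-2D(K)\le0$, and by (2.6) its value at $0$ is at most $-c[f^\circ]_0^2$. It must therefore vanish identically. So $LK=0$ and $v_3\partial_yK=0$, which gives $K=0$. Finally, $f^\circ=0$ forces $u=0$ and $\theta=0$.

*Step 2: reduction to $PS=0$ and $Jg=0$.* Let $\mathcal E=\{h\in\mathcal H^s:Lh\in\mathcal H^{-s}\}$. We claim that $h\mapsto P(v_3h)$ maps $\mathcal E$ onto $\mathcal N$.

Suppose $\chi\in\mathcal N$ is orthogonal to the image. Since $\mathcal N\subset\mathcal E$, we get $P(v_3\chi)=0$. Then $h=L^{-1}(v_3\chi)$ lies in $\mathcal E$, and $D(h)=\langle v_3\chi,h\rangle=0$. Hence $\chi=0$, as claimed.

Let $\mathsf E$ be a linear right inverse of this map, and put $K_*(y)=-\mathsf E\int_y^\infty PS$. Then $K_*\in\mathcal Y$, and $v_3\partial_yK_*+LK_*$ is an element of $\mathcal X^{-s}$ with projection $PS$. Subtracting $K_*$ reduces the problem to $PS=0$. Since $J\mathcal B(v_3M)=1$, shifting $u_3$ reduces it further to $Jg=0$.

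*Step 3: slabs.* Proposition 3.1, with $\varepsilon=1$, gives a solution $f$ on $(0,\ell)$ with source $S$, boundary datum $g$ at $0$, and datum $0$ at $\ell$. Add a multiple of $M$ so that $z_f(0)=0$. In this step, constants may depend on $S$ and $g$ but not on $\ell$.

Since $\langle S,f\rangle=\langle S,f-Pf\rangle$ and $Jg=0$, it follows from (1.2), (2.3) and (2.6) that
$$
\int_0^\ell D(f)\,dy+[f^\circ]^2_0\le C.\tag{B.1}
$$

Let $\Pi$ be the orthogonal projection onto $\mathcal N$ in $L^2(v_3^2dv)$. It extends boundedly to $H^0_{-2}$ and to $L^2(|v_3|dv)$. Put $q=\Pi f$ and $h=f-q=(I-\Pi)(f-Pf)$.

For $\chi\in\mathcal N$ we have $\partial_y\langle v_3^2q,\chi\rangle=\langle S-Lf,v_3\chi\rangle$. Hence, for almost every $y$,
$$
|h|^2_{s,-2}\le CD(f),\qquad|q'|^2\le C\big(D(f)+|S|^2_{-s,0}\big).\tag{B.2}
$$
Since $v_3\partial_yh+Lh=S-v_3q'$, we deduce from (1.3) and (B.2) that
$$
2\langle v_3\partial_yh,\langle v\rangle^{2k}h\rangle+c_k|h|^2_{s,k-2}\le C_k\big(D(f)+|S|^2_{-s,k+2}\big).\tag{B.3}
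$$

Formula (2.1), with $\psi=\phi(y)v_3\chi$, shows that $q=z_fM+\Pi f^\circ$ at both endpoints. There we have $h=f^\circ-\Pi f^\circ$ and $\mathcal Bh=\mathcal Bf-\mathcal B\Pi f^\circ$. By (B.1), the quantities $|q(0)|$, $|z_h|$ and $[\mathcal Bh]_{-,k}$ are bounded. Integrating (B.3) and using (2.3) and (2.7), we obtain
$$
\|h\|_{s,k-2}+[h]_k+\|q'\|_{L^2}+|q(0)|\le C_k .
$$

Let $\ell\to\infty$ and take weak limits on bounded intervals. We get a solution $f=q+h$ on $\mathbb R_+$, with $q=\Pi f$ and $\mathcal Bf=g$. For all $k$, it satisfies $[f]_k<\infty$ and $h\in L^2(\mathbb R_+;H^s_k)$. The inequalities (B.2) and (B.3) hold for this solution too, since they follow from the equation.

*Step 4: decay.* Let $\mathsf V$ be the symmetric operator $\chi\mapsto P(v_3\chi)$ on $\mathcal N$. The flux $P(v_3f)=\mathsf Vq+P(v_3h)$ is constant, and its last term is square integrable on $\mathbb R_+$. So the flux equals $\mathsf Vq_*$ for some $q_*\in\mathcal N$.

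Put $\tilde f=f-q_*$ and $\tilde q=q-q_*$. Then $P(v_3\tilde f)=0$, which gives
$$
\mathsf V\tilde q=-P(v_3h),\qquad\langle v_3\tilde f,\tilde f\rangle=\langle v_3h,h\rangle-\langle\mathsf V\tilde q,\tilde q\rangle .
$$
Since $\mathsf V$ is symmetric, $|\langle\mathsf V\tilde q,\tilde q\rangle|\le C|\mathsf V\tilde q|^2$. Hence $|\langle v_3\tilde f,\tilde f\rangle|\le C|h|^2_{0,1}$. Moreover, by (B.2),
$$
\partial_y\langle v_3\tilde f,\tilde f\rangle=-2D(f)+2\langle S,h\rangle\le-D(f)+C|S|^2_{-s,2}.
$$

Add $A$ times this inequality to (B.3), with $A$ large. The function $\Psi=\langle v_3h,\langle v\rangle^{2k}h\rangle+A\langle v_3\tilde f,\tilde f\rangle$ then satisfies
$$
\Psi'+c_k|h|^2_{s,k-2}\le C_k|S|^2_{-s,k+2},\qquad|\Psi|\le C_k|h|^2_{0,k+1}.
$$
In particular $\Psi$ is integrable, so it tends to zero along a sequence. Multiply by $\min(y,R)^j$ with $j\ge1$, integrate, and let $R\to\infty$. This gives
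$$
\int_0^\infty y^j|h|^2_{s,k-2}\,dy\le C_{j,k}\Big(1+\int_0^\infty y^{j-1}|h|^2_{0,k+1}\,dy\Big).
$$

The case $j=0$ is known for all $k$. Induction on $j$ therefore gives $h\in\mathcal X^s$. By (B.2) and $D(f)\le C|h|_{s,2}^2$, we also have $(1+y)^jq'\in L^2$ for all $j$.

So $q$ has a limit $q_\infty=m(p,u,\theta)$, which it approaches faster than any power of $y$. Then $K=f-q_\infty$ belongs to $\mathcal Y$. Since $\mathcal BM=0$, the triple $(K,u,\theta)$ solves the problem. $\square$
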